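\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\O{{\mathcal O}}
\def\N{{\mathcal N}}
\def\GL{{\rm GL}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Universal equivalence controls weak approximation\\ on cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension at least two over a number field. We show that whether an adelic point of $X$ is a limit of rational points depends only on the classes of its components under Manin's universal equivalence. No place is excluded, and nothing is assumed about the reduction of $X$. For surfaces, universal equivalence may be replaced by rational equivalence at all large primes of good or nodal reduction. For $100\%$ of cubic surfaces over $\Q$, ordered by height, we prove that every adelic point that is everywhere locally rationally equivalent to a rational point is a limit of rational points.
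\end{abstract}

\section{Introduction}

A smooth quadric with a rational point satisfies weak approximation: its rational points are dense in its adelic points. Cubics behave differently. In 1962, Swinnerton-Dyer~\cite{SD62} found a smooth cubic surface over $\Q$ with two real components, only one of which contains rational points. Colliot-Th\'el\`ene and Sansuc~\cite{CTS} conjectured that the Brauer--Manin obstruction accounts for all such examples. Their conjecture has two kinds of consequences. It predicts that rational points exist in certain classes of adelic points, and it predicts that they are dense in every class that they meet. This article concerns the second prediction.

The closest earlier work is that of Swinnerton-Dyer~\cite{SD01}. By composing tangent curves, he showed that a smooth cubic surface with a rational point satisfies weak approximation away from a finite set of places, which depends on the surface. For certain diagonal surfaces he also dealt with the remaining places. For cubics in sufficiently many variables, weak approximation follows from the circle method~\cite{Skinner}. On the statistical side, Browning and Zanoli~\cite{BZ} recently proved the Hasse principle for $100\%$ of cubic surfaces over $\Q$. This was the Fano case of the Poonen--Voloch conjecture~\cite{PV} left open by Browning, Le Boudec, and Sawin~\cite{BLS}.

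What happens at the places that Swinnerton-Dyer's theorem leaves out? We show that the closure of the rational points is governed, at every place, by the collinearity relations among the local points.

\subsection{Main results}

Let $k$ be a number field, and let $X\subset\P^n$, $n\geq3$, be a smooth cubic hypersurface over $k$. Write $C$ for the closure of $X(k)$ in $\prod_vX(k_v)$.

Let $F\supset k$ be a field. Points $x,y,z\in X(F)$ are {\it collinear} if $x+y+z$ is the intersection cycle of $X$ with an $F$-line, or if they lie on an $F$-line contained in $X$. Following Manin~\cite[Chapter II]{Manin}, an equivalence relation on $X(F)$ is {\it admissible} if the classes of $x$ and $y$ in a collinear triple determine the class of $z$. {\it Universal equivalence}, written $\sim$, is the finest admissible relation. Over a local field its classes are open and finite in number; they are studied in \cite{SD81,KSH}.

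\begin{theorem}\label{main}
Let $(\xi_v)\in C$, and let $\eta_v\in X(k_v)$ satisfy $\eta_v\sim\xi_v$ for every place $v$. Then $(\eta_v)\in C$.
\end{theorem}
Thus $X$ satisfies weak approximation at a finite set $T$ of places if and only if $X(k)$ maps onto the finite set $\prod_{v\in T}X(k_v)/\!\sim$.

Rational equivalence of zero-cycles is admissible, and the Brauer--Manin pairing factors through it. For surfaces, the conjecture of \cite{CTS} therefore predicts Theorem~\ref{main} with rational equivalence in place of $\sim$. Let $p_0$ be a sufficiently large absolute constant. We call a finite place $v$ {\it mild} for a cubic surface if its residue characteristic exceeds $p_0$, and the surface has an equation over $\O_v$ whose reduction is either smooth or has a single singular point, an ordinary node.

\begin{theorem}\label{main2}
Suppose that $X$ is a surface, and let $(\xi_v)\in C$. Let $\eta_v\in X(k_v)$ be rationally equivalent to $\xi_v$ at every mild place, and universally equivalent to $\xi_v$ at every other place. Then $(\eta_v)\in C$.
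\end{theorem}

For almost all surfaces over $\Q$ we can remove the restriction on the places. We order integral quaternary cubic forms $f$ by the largest absolute value of their coefficients, and write $X_f$ for the surface $f=0$.

\begin{theorem}\label{main3}
For $100\%$ of forms $f$, the following holds. If $P\in X_f(\Q)$, and $\eta_v\in X_f(\Q_v)$ is rationally equivalent to $P$ over $\Q_v$ for every $v$, then $(\eta_v)$ is a limit of rational points of $X_f$.
\end{theorem}

\subsection{Method of proof}

Chords through rational points allow us to move a rational point slightly at one place while keeping it nearly fixed at the others. Universal equivalence also uses chords through arbitrary {\it local} points, which need not be close to any rational point. However, every local line through a rational point is close to a rational line. The other two points on that line are defined over a quadratic extension in which the given place splits. Over this extension we may move the two points independently, and then take the third point on the line joining them. Theorem~\ref{main} follows by applying this observation over all extensions of $k$ at once. Descent from a pair of conjugate points is classical. It was used for unirationality by Koll\'ar~\cite{Kollar}, and for weak approximation over function fields by Tian~\cite{Tian}.

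At a mild place we show that there are at most two universal equivalence classes. In all but one configuration they either coincide or are rationally inequivalent. In the remaining configuration we pass from one to the other using a twisted cubic that lies on the surface only modulo the prime. Residual intersection with auxiliary curves is a method familiar from the work of Coray~\cite{Coray}.

For Theorem~\ref{main3}, it remains to find rational points in prescribed classes at the small places. We do this by a form of the second moment method of \cite{BLS,BZ}.

\subsection{What remains open}

We do not prove the conjecture of Colliot-Th\'el\`ene and Sansuc, nor that $100\%$ of cubic surfaces satisfy weak approximation. For the latter, the points that we cannot reach are those of odd level in Proposition~\ref{inequiv}. They occur only at primes whose square divides the discriminant. The argument of Section~5 would give weak approximation for $100\%$ of surfaces if the upper density of forms having such a prime $p>M$ tended to zero as $M\to\infty$.

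\section{The closure of the rational points is a union of products of universal equivalence classes (Proof of Theorem 1)}

A collinear triple $(x,y,z)$ is {\it transversal} if its points are distinct and its line is not contained in $X$. We then also call the pair $(x,y)$ transversal, and write $z=x\circ y$. Transversality is an open condition, and $y\mapsto x\circ y$ is a local isomorphism at such a pair.

For every $x$, the pair $(x,y)$ is transversal for general $y$. Indeed, if $x=(1:0:\cdots:0)$, then $X$ has an equation $x_0^2x_1+x_0q+c=0$, and $q^2-4x_1c\ne0$ because $X$ is integral.

We may assume that $X(k)\neq\emptyset$. By Koll\'ar's theorem~\cite{Kollar}, $X$ is then unirational over $k$. Fix a smooth $k$-morphism $\varphi:U\to X$, with $U$ a nonempty open subset of an affine space.

Fix a place $v$ and put $F=k_v$. Consider all pairs $(K,w)$, where $K/k$ is finite and $w\mid v$ has $K_w=F$. Let $C_K$ be the closure of $X(K)$ in $\prod_uX(K_u)$. For $\xi$ in this product and $x\in X(F)$, let $\xi[x]$ be the result of replacing $\xi_w$ by $x$. We define an equivalence relation on $X(F)$ by writing $x\approx x'$ if
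\[
\xi[x]\in C_K\iff\xi[x']\in C_K\qquad\mbox{for all $(K,w)$ and all $\xi$.}
\]
We will show that $\approx$ is admissible.

\begin{lemma}\label{open}
The classes of $\approx$ are open.
\end{lemma}

\begin{proof}
Given $x\in X(F)$, choose $a_w\in U(F)$ with $(x,\varphi(a_w))$ transversal. The map $\varphi$ is open on $F$-points. So for all $x_1,x_2$ near $x$ there is $b_w\in U(F)$ with
$(x_1\circ\varphi(a_w))\circ\varphi(b_w)=x_2$, both pairs being transversal.

Suppose that $\xi[x_1]\in C_K$, and let $T\ni w$ be a finite set of places of $K$. For $u\in T\setminus\{w\}$, choose $a_u=b_u\in U(K_u)$ with $(\xi_u,\varphi(a_u))$ transversal. Approximate $\xi[x_1]$, $(a_u)$, and $(b_u)$ on $T$ by $P\in X(K)$ and $a,b\in U(K)$. Then $(P\circ\varphi(a))\circ\varphi(b)$ approximates $\xi[x_2]$ on $T$. Hence $\xi[x_2]\in C_K$.
\end{proof}

\begin{lemma}\label{tower}
Let $(x,y,z)$ and $(x',y',z')$ be transversal triples in $X(F)$. If $x\approx x'$ and $y\approx y'$, then $z\approx z'$.
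\end{lemma}

\begin{proof}
Suppose that $\zeta=\xi[z]\in C_K$, and let $T\ni w$ be finite. For each $u\in T$ choose a transversal triple $(x_u,y_u,\zeta_u)$ in $X(K_u)$, taking the given one at $w$. Choose $P\in X(K)$ close to $\zeta$ on $T$, and a $K$-line through $P$ close to the lines of these triples.

This line meets $X$ in $P$ and in a point $P'\in X(K')$, where $K'$ is an \'etale quadratic $K$-algebra. Every $u\in T$ splits in $K'$, and the two components of $P'$ above $u$ are close to $x_u$ and $y_u$. By Lemma~\ref{open}, the components at the two places $w_1,w_2$ above $w$ are $\approx x'$ and $\approx y'$ respectively.

Apply the definition of $\approx$ to $(K',w_1)$ and then to $(K',w_2)$. (If $K'=K\times K$, apply it to each factor.) We obtain $P''\in X(K')$ that is as close as we wish to $x'$ at $w_1$, to $y'$ at $w_2$, and to $P'$ at the other places above $T$. The line joining $P''$ to its conjugate is defined over $K$. Its third point of intersection with $X$ is close to $z'$ at $w$, and close to $\zeta_u$ at the other $u\in T$. Hence $\xi[z']\in C_K$. The converse follows by symmetry.
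\end{proof}

\begin{lemma}\label{limit}
Every collinear triple in $X(F)$ is a limit of transversal triples in $X(F)$.
\end{lemma}

\begin{proof}
Let $\ell$ be the line of the triple $(x,y,z)$. Suppose first that $\ell\not\subset X$. There are pairs of distinct points near $(x,y)$ that span lines near $\ell$. This is clear if $x\neq y$; if $x=y$, take two points on an analytic arc in $X(F)$ tangent to $\ell$. Perturb such a pair to make it transversal. Its third point is then near $z$, by continuity of roots.

Now let $\ell\subset X$. We may assume that $x,y,z$ are distinct. Let $f$ define $X$, and let $\lambda$ be a linear parametrization of $\ell$. The binary quadratic forms $\partial_if(\lambda)$ have no common zero, so their multiples by linear forms span all binary cubic forms. Thus $\lambda\mapsto f(\lambda)$ is a submersion at $\lambda$. If $g$ is a binary cubic with zeros $x,y,z$, we can therefore solve $f(\lambda_\varepsilon)=\varepsilon g$ with $\lambda_\varepsilon\to\lambda$ as $\varepsilon\to0$.
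\end{proof}

Lemmas~\ref{open}--\ref{limit} show that $\approx$ is admissible, so $x\sim x'$ implies $x\approx x'$. Taking $K=k$, we may replace any finite number of the $\xi_v$ by the $\eta_v$ without leaving $C$. Since $C$ is closed, this proves Theorem~\ref{main}.

\section{At a mild place, a cubic surface has at most two universal equivalence classes}

From now on $X$ is a surface. Write $[x]$ for the universal equivalence class of $x$, and put $[x]\circ[y]=[z]$ when $(x,y,z)$ is collinear. This operation is commutative and satisfies $(a\circ b)\circ b=a$. For a smooth point $q$, let $R_q$ be the section of the surface by its tangent plane at $q$. Every point $x\neq q$ of $R_q(F)$ has class $[q]\circ[q]$.

\begin{lemma}\label{patch}
Consider a cubic surface that is smooth or has a single ordinary node, in characteristic other than $2$ and $3$. Let $q\ne q'$ be smooth points lying on none of its finitely many lines. Then $(x,x')\mapsto x\circ x'$ is defined and \'etale on a dense open subset of $R_q\times R_{q'}$.
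\end{lemma}

\begin{proof}
The two curves are integral cubics in different planes. So for general $(x,x')$, neither point lies in the tangent plane to the surface at the other, and the pair is transversal. The tangent lines to $R_q$ do not all pass through one point. Hence the tangent lines to the two curves at $x$ and $x'$ are skew in general. Together with the line $xx'$, they span two different planes. These planes cut the tangent plane at $x\circ x'$ in the images of the two partial derivatives, which are therefore independent.
\end{proof}

Let $F$ be the completion at a mild place, with valuation $v$, integers $\O$, uniformizer $\pi$, and residue field $\F$. Bars denote reduction. All varieties below have bounded degree. By the Lang--Weil estimate~\cite{LW}, we can therefore make each required choice of a general $\F$-point once $p_0$ is large.

The next proof follows the approach of Swinnerton-Dyer, who treated good reduction in~\cite{SD81,SD01}.

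\begin{proposition}\label{smooth}
The points of $X(F)$ with smooth reduction all lie in one class $c_0$, and $c_0\circ c_0=c_0$.
\end{proposition}

\begin{proof}
Choose $q,q'\in X(F)$ whose reductions satisfy Lemma~\ref{patch}. Let $\theta:Y\to\bar X$ be the resulting \'etale map, with $Y\subset R_{\bar q}\times R_{\bar q'}$. By Hensel's lemma, all points reducing into $\theta(Y(\F))$ lie in one class. Let $Z\subset Y\times Y$ consist of the pairs with transversal images, and define $\rho:Z\to\bar X$ by $\rho(y,y')=\theta(y)\circ\theta(y')$. Then all points reducing into $\rho(Z(\F))$ also lie in one class $a$.

We claim that the general fibre of $\rho$ is geometrically irreducible. Work over $\bar\F$, and let $L$ be the Galois closure of the function field extension given by $\theta$. Projecting the two cubics from a general point shows that $\deg\theta\leq9$, so $L$ has degree prime to the characteristic. Let $D\subset\bar X$ be a curve outside which $L$ is unramified, and let $\tau_s$ be the birational involution $y\mapsto s\circ y$.

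Fix a smooth point $b$ of $\bar X$ on each component of $D$. For general $s$, each pair $(s,b)$ is transversal and $s\circ b\notin D$. Thus $\tau_s^*L$ is unramified along $D$. It follows that $L\cap\tau_s^*L$ is unramified in codimension one, and hence, by purity, over the smooth locus of $\bar X$.

This smooth locus contains an open subset isomorphic to $\A^2$ minus finitely many points. That is clear if $\bar X$ is smooth. If $\bar X$ is nodal, its resolution is the blow-up of six points on a conic, and the conic lies over the node; a quadratic transformation centred at three of the points turns the conic into a line. Such an open subset has no nontrivial Galois \'etale cover of degree prime to the characteristic. So $L$ and $\tau_s^*L$ are linearly disjoint, and $\rho^{-1}(s)$ is irreducible, as claimed.

The data $(\bar X,\bar q,\bar q')$ vary in a family of finite type over $\Z$, and geometric irreducibility is a constructible condition. By Lang--Weil, $\rho(Z(\F))$ therefore contains all but $O(\#\F)$ points of $\bar X(\F)$, with an absolute constant. Given $x$ with smooth reduction, we can now choose $y$ such that $(\bar x,\bar y)$ is transversal and both $\bar y$ and $\bar x\circ\bar y$ lie in $\rho(Z(\F))$. Then $[x]=a\circ a$, which proves both assertions.
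\end{proof}

Now suppose that $\bar X$ is nodal. By Hensel's lemma, there are affine coordinates $u\in\A^3$ over $\O$ in which the node is the reduction of the origin and $X$ is given by
\[
f(u)=c+Q(u)+G(u)=0 .
\]
Here $Q$ is a quadratic form with nondegenerate reduction, $G$ is a cubic form, and $m=v(c)\geq1$. We also write $Q$ for the associated bilinear form. The six distinct points $\bar Q=\bar G=0$ of $\P^2$ give the six lines of $\bar X$ through the node.

A point reducing to the node has the form $x=\pi^ju$, with $u$ primitive and $j\geq1$. We call $j$ its {\it level}; points with smooth reduction have level $0$. For $j\geq1$ we have $2j\leq m$ and
\begin{equation}\label{level}
Q(u)\equiv-c\pi^{-2j}\pmod\pi ,\qquad \nabla f(x)\equiv 2\pi^jQ(u,\cdot)\pmod{\pi^{j+1}}.
\end{equation}
Conversely, when $2\leq2j\leq m$, every nonzero solution of the first congruence lifts to a point of level $j$. If $m=1$ there is nothing further to prove, so assume that $m\geq2$.

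\begin{proposition}\label{two}
All points of even level lie in $c_0$, and all points of odd level lie in one class $c_1$. Moreover, $c_0\circ c_1=c_1$ and $c_1\circ c_1=c_0$.
\end{proposition}

\begin{proof}
Let $x=\pi^ju$ have level $j\geq1$. A line through $x$ with primitive direction $d$ satisfying $\bar Q(\bar d)\ne0$ meets $X$ in two points reducing to the node and one point of level $0$. Some tangent line at $x$ is of this kind, so $[x]\circ[x]=c_0$. Likewise, if $x'=\pi^ju'$ has the same level and $\bar Q(\bar u-\bar u')\neq0$, then $[x]\circ[x']=c_0$, whence $[x']=[x]$. Any two points of level $j$ are related in this way to a general third one. So the points of level $j$ lie in one class $c_j$, with $c_j\circ c_j=c_0$ and $c_j\circ c_0=c_j$.

Now let $j\geq2$. Choose $x'=\pi u'$ of level $1$ with $\bar G(\bar u')\bar Q(\bar u,\bar u')\ne0$, and put $d=(x'-x)/\pi$. Then
\[
f(x+td)=t\,(a+bt+G(d)t^2),
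\]
where $v(a)=j$ and $G(d)$ is a unit. One nonzero root is $\pi$, so the other has valuation $j-1$ and gives a point of level $j-1$. Hence $c_j=c_1\circ c_{j-1}$, and the result follows by induction.
\end{proof}

To decide when $c_0=c_1$, we will lift curves from $\bar X$ to $\P^3$.

\begin{lemma}\label{curves}
Let $\bar\gamma:\P^1\to\bar X$ be an embedding over $\F$ onto a line or a twisted cubic, of degree $e$, sending $t_0$ to the node. Let $g$ be a binary form of degree $3e$ over $\F$ vanishing at $t_0$. Then $\bar\gamma$ lifts to $\gamma:\P^1\to\P^3$ over $\O$ with $f(\gamma)\equiv\pi g\pmod{\pi^2}$, where $f$ is homogenized. If $t_0$ is a simple zero of $g$, the corresponding point of intersection with $X$ has level $1$.
\end{lemma}

\begin{proof}
For any lift, the reduction of $f(\gamma)/\pi$ vanishes at $t_0$, since $m\geq2$. Replacing $\gamma$ by $\gamma+\pi\delta$ adds $\sum\bar\delta_i\,\partial_i\bar f(\bar\gamma)$ to this reduction. The forms $\partial_i\bar f(\bar\gamma)$ have a simple common zero at $t_0$ and no other, so they define a surjection
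\[
\O_{\P^1}(e)^4\longrightarrow\O_{\P^1}(3e)(-t_0).
\]
Its kernel contains the subbundle $\O_{\P^1}(1)^2$ given by the partial derivatives of $\bar\gamma$, and the quotient is a line bundle of degree $e-1$. The kernel thus has no $H^1$, so the map is surjective on sections. The last assertion follows from (\ref{level}), because the derivative of $f(\gamma)$ at that point has valuation $1$.
\end{proof}

When $m$ is even, let $\mathcal Q\subset\P^3_\F$ be the smooth quadric obtained by reducing $Q(u)+c\pi^{-m}z^2=0$.

\begin{proposition}\label{equal}
We have $c_0=c_1$ in each of the following cases:
\begin{itemize}
\item[{\rm (a)}] $m$ is odd;
\item[{\rm (b)}] $m$ is even and $\mathcal Q$ is split;
\item[{\rm (c)}] one of the six lines through the node is defined over $\F$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Write $m=2j+1$. Choose $t_1,t_2,t_3$ with valuations $j,j,1$ and $\sum1/t_i=0$. For $\beta\in\F^\times$, the curve $\bar Q=0$, $\bar G=\beta$ in $\A^3$ is smooth. It is also geometrically irreducible, being birational to a cyclic triple cover of a conic branched at six points. We can therefore find $d\in\O^3$ with
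\[
G(d)=-c/(t_1t_2t_3),\qquad Q(d)=-G(d)(t_1+t_2+t_3).
\]
Then $f(td)=G(d)\prod(t-t_i)$, so $c_1=c_j\circ c_j=c_0$.

(b) Choose $\bar d$ with $\bar Q(\bar d)=0\neq\bar G(\bar d)$. Choose an affine point $\bar u$ on an $\F$-line of $\mathcal Q$ with direction $\bar d$, and lift it to a point $x$ of level $m/2$. For $d$ tangent to $X$ at $x$, we have $f(x+td)=t^2(b(d)+G(d)t)$. The binary quadratic form $b$ reduces to the nondegenerate form $\bar Q|_{\bar u^\perp}$, so $\bar d$ has a lift with $v(b(d))=1$. The residual point then has level $1$, and $c_1=[x]\circ[x]=c_0$.

(c) Apply Lemma~\ref{curves} to the line, taking $g$ with three distinct zeros over $\F$. This gives $c_1=c_0\circ c_0=c_0$.
\end{proof}

\section{At a mild place, rationally equivalent points may be exchanged (Proof of Theorem 2)}

We keep the notation of Section~3, and assume that none of the cases of Proposition~\ref{equal} holds. Thus $m$ is even, $\mathcal Q$ is not split, and Frobenius fixes none of the six lines. Either all of its cycles on the lines have even length, or it has two cycles of length three.

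\begin{proposition}\label{inequiv}
If all the cycles have even length, then no point of odd level is rationally equivalent to a point of even level.
\end{proposition}

\begin{proof}
Let $\mathcal X\subset\P^3_\O\times_\O\P^3_\O$ be the closure of the graph of the map $(z:u)\mapsto(\pi^{m/2}z:u)$ on $X$. The pullbacks $\mathcal L,\mathcal L'$ of the two hyperplane bundles are identified on the generic fibre. So $\mathcal L\otimes\mathcal L'^{-1}$ is given by a Cartier divisor $D$ supported on the special fibre. The closure of a point of level $j$ has intersection number $j$ with $D$.

If a zero-cycle on $X$ is rationally trivial, then its closure is rationally equivalent on $\mathcal X$ to a cycle in the special fibre. By \cite[\S20.1]{Fulton}, it thus suffices to show that $D\cdot\Gamma$ is even for every integral $\F$-curve $\Gamma$ in that fibre.

If the first projection contracts $\Gamma$ to the node, then the second embeds it in $\mathcal Q$. Every $\F$-curve on a nonsplit quadric has even degree, so $D\cdot\Gamma$ is even.

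Otherwise the second projection restricts to projection from the node. Then $D\cdot\Gamma$ is the intersection number of the strict transform of $\Gamma$ with the exceptional curve on the resolution of $\bar X$. This resolution is $\P^2_\F$ blown up at the six points, and the exceptional curve has class $2\ell-\sum e_i$. The strict transform has class $a\ell-\sum b_ie_i$, with $b_i$ constant along each Frobenius cycle. Hence $D\cdot\Gamma=2a-\sum b_i$ is even.
\end{proof}

\begin{proposition}\label{swap}
Suppose that $X(k)\ne\emptyset$, and that at $v$ there are two cycles of length three. Let $T$ be a finite set of other places. Then there are $P_0,P_1\in X(k)$ that are universally equivalent at every place of $T$, and that lie in $c_0$ and $c_1$ respectively at $v$.
\end{proposition}

\begin{proof}
None of the six lines is defined over the quadratic extension of $\F$. This has the following consequence.
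\begin{itemize}
\item[$(*)$] Let a line be defined over an extension of $F$ of degree at most two, and suppose that its reduction passes through the node. Then it is not contained in $X$, and at least two of its three intersection points with $X$ reduce to the node.
\end{itemize}

Let $W$ parametrize tuples $(\Gamma;x_1,\ldots,x_5)$, where the $x_i$ are smooth points of the surface in linear general position, and $\Gamma$ is a smooth twisted cubic through them that is tangent to the surface at $x_1$ and $x_2$. This definition makes sense over $k$ and over $\O$.

Take $x_1,\ldots,x_4$ as the coordinate points, and $x_5=(1:1:1:1)$. The twisted cubics through these points are
\[
t\longmapsto\Bigl(\frac1{t-b_1}:\cdots:\frac1{t-b_4}\Bigr),
\]
where the $b_i$ are distinct and are taken modulo affine transformations. The one through a sixth point $z$ in general position has $b_i=1/z_i$. If $\sum_{j\neq i}\alpha_{ij}z_j=0$ is the tangent plane at $x_i$, then tangency there means
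\begin{equation}\label{tang}
\sum_{j\ne i}\frac{\alpha_{ij}}{b_i-b_j}=0 .
\end{equation}
Normalize $b_1=0$ and $b_2=1$. In the variables $1/b_3,1/b_4$, the two equations (\ref{tang}) have degrees one and two. So each fibre of $W\to X^5$ has at most two isolated points.

\medskip\noindent{\it A special tuple.} In the plane model of $\bar X$, take a general $\F$-conic through the three points of one Frobenius cycle. Its image is a twisted cubic $\bar\Gamma\subset\bar X$ through the node. Parametrize it by $\bar\gamma$, with the node at $t_0$. Choose general $t_1,\ldots,t_6\in\F$, and put $\bar x_i=\bar\gamma(t_i)$.

The map $W\to X^5$ is \'etale at $(\bar\Gamma;\bar x_1,\ldots,\bar x_5)$. To see this, note that $d\bar f$ maps the normal bundle $\O_{\P^1}(5)^2$ of $\bar\Gamma$ onto $\O_{\P^1}(9)(-t_0)$. It is therefore given by two coprime cubic forms $h_1,h_2$. On a first-order deformation through the five points, $\bar f$ restricts to $\prod_{i=0}^5(t-t_i)$ times a linear combination of $h_1$ and $h_2$. Tangency requires this combination to vanish at $t_1$ and $t_2$. For general $t_1,t_2$ these are two independent conditions on a smooth two-parameter family, as required.

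Apply Lemma~\ref{curves} with $g$ having double zeros at $t_1,t_2$ and simple zeros at $t_0,t_3,t_4,t_5,t_6$. This gives a point of $W(\O/\pi^2)$. By \'etaleness, every lift ${\bf x}\in X(\O)^5$ of its five points extends to a point $(\Gamma;{\bf x})\in W(\O)$ lifting it. We then have
\[
\Gamma\cdot X=2x_1+2x_2+x_3+x_4+x_5+y+y',
\]
where $y$ has level $1$ and $y'$ has level $0$. The third point $r$ on the line $yy'$ therefore lies in $c_1$.

Let $W_0$ be the irreducible component of $W$ over $k$ through $(\Gamma;{\bf x})$. It has degree one or two over $X^5$, and the construction of $r$ defines a rational map $W_0\dashrightarrow X$. If this map factors through $X^5$, call the induced map $\Psi$. Otherwise its two conjugate values $r,r'$ span a line over $k(X^5)$. In that case let $\Psi$ be the third point of intersection, or any $k(X^5)$-point of the line if the line lies in $X$.

In either case $\Psi:X^5\dashrightarrow X$ is defined over $k$. Let $\Omega\subset X^5$ be a dense open set over which $W_0$ is finite \'etale and all these constructions are regular. After a small perturbation we have ${\bf x}\in\Omega(F)$.

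Suppose that there is a second solution $\Gamma'$ above ${\bf x}$. No geometric point $z$ of $\Gamma'$ reduces to the node. Otherwise its parameters $1/z_i$ would reduce to those of $\bar\Gamma$, and \'etaleness would give $\Gamma'=\Gamma$. By $(*)$, it follows that $r'\in c_0$. In every case, then, $\Psi({\bf x})\in c_1$.

\medskip\noindent{\it A general tuple.} Choose five smooth $\F$-points that are in general position together with the node, such that the twisted cubic through all six is not tangent to $\bar X$ at the first point. This is possible. Indeed, take the first four points and the node as the coordinate frame. By (\ref{tang}), tangency would put the fifth point on the cubic surface
\[
\sum_{j\neq1}\alpha_{1j}z_j\prod_{i\neq1,j}(z_i-z_1)=0.
\]
This surface is singular at the second point, so it is not $\bar X$.

Lift the five points to ${\bf x}'\in\Omega(F)$. No solution above ${\bf x}'$ has a point reducing to the node, since such a solution would reduce to the twisted cubic through the six points. Applying $(*)$ twice gives $\Psi({\bf x}')\in c_0$.

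\medskip\noindent{\it Approximation.} Some $P\in X(k)$ lies in $c_0$ at $v$, because $c_j\circ c_j=c_0$ for every $j$. For $u\in T$, choose ${\bf x}_u\in\Omega(k_u)$ with all five entries universally equivalent to $P$. All entries of ${\bf x}$ and ${\bf x}'$ lie in $c_0$. By Theorem~\ref{main}, we can approximate both $({\bf x}',({\bf x}_u))$ and $({\bf x},({\bf x}_u))$ by points of $\Omega(k)$. Their images under $\Psi$ are the required $P_0$ and $P_1$.
\end{proof}

To prove Theorem~\ref{main2}, fix a finite set $T$ of places, and choose $P\in X(k)$ with $P\sim\xi_u$ for all $u\in T$. Suppose that $\eta_v\not\sim\xi_v$ for some $v\in T$. By Propositions~\ref{smooth}, \ref{two}, \ref{equal}, and~\ref{inequiv}, these two points lie in $c_0$ and $c_1$ in some order, and Proposition~\ref{swap} applies at $v$.

Take $P_0,P_1$ as in that proposition, for the set $T\setminus\{v\}$. Completing collinear triples twice gives a rational point of class $([P]\circ[P_0])\circ[P_1]$. This class is $[\eta_v]$ at $v$, and is $[P]$ at the other places of $T$. Repeating the process, we obtain a rational point universally equivalent to $\eta_u$ for every $u\in T$. Theorem~\ref{main} now completes the proof.

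\section{Almost all cubic surfaces have rational points in every class at the small places (Proof of Theorem 3)}

Let $V$ be the $20$-dimensional space of quaternary cubic forms. We first check that universal equivalence classes are open uniformly in the surface.

\begin{lemma}\label{uniform}
Let $f_0\in V(\Q_v)$ be nonsingular. There are a compact neighbourhood $\N_v$ of $f_0$ and finitely many open sets $U_i\subset\P^3(\Q_v)$ with the following property. For each $f\in\N_v$, the sets $X_f(\Q_v)\cap U_i$ are nonempty, they cover $X_f(\Q_v)$, and each lies in a single class.
\end{lemma}

\begin{proof}
Let $x_0\in X_{f_0}(\Q_v)$. Choose $q,q'$ and a $\Q_v$-point $(x,x')$ of the \'etale locus in Lemma~\ref{patch} such that $(x_0,x\circ x')$ is transversal. Put $a=x_0\circ(x\circ x')$. The map $(y,y')\mapsto a\circ(y\circ y')$ on $R_q\times R_{q'}$ is \'etale at $(x,x')$ and sends it to $x_0$. Its values nearby lie in one class.

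The points $q,q',a$ deform analytically with $f$. By the inverse function theorem with parameters, the deformed map covers the zeros of $f$ in a fixed neighbourhood of $x_0$. The lemma follows by compactness.
\end{proof}

Let $M\geq p_0$, and let $\Sigma$ consist of $\infty$ and the primes $p\leq M$. Given $H$, we map $f\in V(\Z)$ to $V(\R)\times\prod_{p\leq M}V(\Z_p)$, using $f/H$ as the real component. Here mildness refers to the reduction of $f$ itself.

\begin{proposition}\label{count}
Let $\N$ be a compact subset of this product, and let $U\subset\prod_{v\in\Sigma}\P^3(\Q_v)$ be open. Suppose that every member of $\N$ has a nonsingular zero in $U$. Consider the forms $f\in V(\Z)$ that map into $\N$ and are mild at all $p>M$. As $H\to\infty$, all but $o(H^{20})$ of them have a rational zero in $U$ with smooth reduction at every $p>M$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and $M'>\max(M,1/\varepsilon)$. Consider tuples $(f_v^0)$, indexed by $\infty$ and the primes $p\leq M'$, that lie in $\N$ on $\Sigma$ and are mild for $M<p\leq M'$. They form a compact set.

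Fix one such tuple. Choose nonsingular zeros $x_v^0\in\Q_v^4$, primitive at the finite places, that lie in $U$ on $\Sigma$ and have smooth reduction for $p>M$. Let $\psi_\infty\geq0$ be a smooth bump function with small support around $x^0_\infty$. Let $\psi_p$ be the indicator function of a small ball around $x_p^0$.

Let $\sigma_v(f)$ be the integral of $\psi_v$ against the Leray measure on $f=0$. The function $\sigma=\prod\sigma_v$ is positive and varies by a factor of at most $1+\varepsilon$ on some neighbourhood of $(f^0_v)$. Shrink this neighbourhood so that $f\equiv f_p^0\pmod p$ on it, for all $p\leq M'$. Let $\omega=\prod\omega_v$ be supported there, with $\omega_\infty\geq0$ smooth and each $\omega_p$ the indicator function of a ball. By a partition of unity, it suffices to show that the $\omega$-weighted proportion of exceptional forms is at most $O(\varepsilon)+o(1)$, with an absolute implied constant.

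Put $B=H^{5/4}$ and $\psi(x)=\psi_\infty(x/B)\prod\psi_p(x)$. Let $A$ be a large constant. Call a primitive $x\in\Z^4$ with $\psi(x)\ne0$ {\it balanced} if the lattice $x^\perp\subset\Z^4$ has a basis of vectors of length at most $AB^{1/3}$. An unbalanced $x$ is orthogonal to a primitive vector $a$ of length $O(B^{1/3}A^{-1/2})$, and each such $a$ accounts for $O(B^3/|a|)$ vectors $x$. So only $O(B^4A^{-3/2})$ vectors are unbalanced.

Let $N(f)$ be the sum of $\psi(x)$ over balanced $x$ such that $f(x)=0$ and no prime $p>M'$ divides $\nabla f(x)$. A form with $N(f)>0$ is not exceptional.

\medskip\noindent{\it Counting forms through one or two points.} Let $x\neq y$ be balanced, and let $g$ be the content of $x\wedge y$. Put $w=gB^2/|x\wedge y|$. The three lattices of forms defined by
\[
f(x)=0,\qquad f(x)=f(y)=0,\qquad \nabla f(x)=0
\]
have ranks $19$, $18$, $16$ and covolumes of order $B^3$, $B^6/w$, $B^8$. Indeed, using $\GL_4(\Z)$ to take $x=(1,0,0,0)$ and $y=(*,g,0,0)$, we see that the three evaluation maps have cokernels of orders $1$, $g$, and $3$. Their top exterior powers have norms of order $B^3$, $B^4|x\wedge y|$, and $B^8$.

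Each lattice is spanned over $\Q$ by products of a coordinate with two linear forms taken from the short bases of $x^\perp$ and $y^\perp$, or of two coordinates with one such form. These products have size $O_A(B^{2/3})=o(H)$. Riemann summation therefore gives, uniformly in $x$ and $y$,
\begin{align}
\sum_{f(x)=0}\omega(f)&=H^{19}B^{-3}\bigl(\delta(x)+o(1)\bigr),\label{one}\\
\sum_{f(x)=f(y)=0}\omega(f)&=H^{18}B^{-6}\bigl(\delta(x,y)+o(w)\bigr).\label{pair}
\end{align}
Here $\delta=\prod_v\delta_v$, where $\delta_v$ is the Leray integral of $\omega_v$ over the relevant linear space. At $\infty$ we use $x/B$ and $y/B$. For $p>M'$ we have $\delta_p(x)=1$ and $\delta_p(x,y)=|x\wedge y|_p^{-1}$. Also $\delta(x)\ll1$ and $\delta(x,y)\ll w$.

For $v=\infty$ and for $v\leq M'$, Tonelli's theorem on the incidence varieties gives
\[
\int\psi_v(x)\delta_v(x)\,dx=\int\omega_v\sigma_v,\qquad
\iint\psi_v(x)\psi_v(y)\delta_v(x,y)\,dx\,dy=\int\omega_v\sigma_v^2 .
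\]

\medskip\noindent{\it The first moment.} For fixed $p>M'$, imposing $p\mid\nabla f(x)$ multiplies the main term in (\ref{one}) by $p^{-3}$. For very large primes, note that $\nabla f(x)$ lies in $x^\perp$ and has length $O(HB^2)$. The number of such vectors divisible by a prime $p>E$ is $O_A(1+H^3B^5/E^2)$, and each comes from $O(H^{16}B^{-8})$ forms. These primes thus contribute negligibly as $E\to\infty$.

We now sum (\ref{one}) over primitive $x$, and take $A$ large in terms of $\omega$, $\psi$, and $\varepsilon$. For large $H$ this gives
\begin{equation}\label{first}
\sum_f\omega(f)N(f)\geq(1-O(\varepsilon))\,H^{19}B\int\omega\sigma .
\end{equation}

\medskip\noindent{\it The second moment.} We may drop the condition on $\nabla f(x)$. The terms $x=y$ contribute $O(H^{19}B)=o(H^{18}B^2)$.

For balanced $x$, the rank three lattice $x\wedge\Z^4$ has all its successive minima $\asymp_AB^{2/3}$. So it has $O_A(r^3/B^2)$ nonzero vectors of length at most $r$. For each primitive $z$ in it, there are $O(B^2/|z|)$ vectors $y\neq x$ in our range with $x\wedge y\in\Z z$, and these have $w=B^2/|z|$. Hence
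\[
\sum_{y:\,w>E}w\ \ll\sum_{0<|z|<B^2/E}\frac{B^4}{|z|^2}\ \ll_A\ \frac{B^4}{E}.
\]

When $w\leq E$, we have $g\ll E$ and $|x\wedge y|\geq B^2/E$. In this range $\delta(x,y)$ is bounded. It is continuous in $(x/B,y/B)$, and otherwise depends only on $x$ and $y$ to a fixed modulus. We can therefore bound its sum by the corresponding integral.

Finally, the integral of $|x\wedge y|_p^{-1}$ over $\Z_p^8$ is $1+O(p^{-2})$, since $p^j\mid x\wedge y$ on a set of measure $O(p^{-3j})$. Summing (\ref{pair}) and taking $E$ large, we obtain, for large $H$,
\begin{equation}\label{second}
\sum_f\omega(f)N(f)^2\leq(1+O(\varepsilon))\,H^{18}B^2\int\omega\sigma^2 .
\end{equation}

The total weight is asymptotic to $H^{20}\int\omega$, and $\sigma$ varies by a factor of at most $1+\varepsilon$. By (\ref{first}), (\ref{second}), and the Cauchy--Schwarz inequality, $N(f)>0$ for a weighted proportion $1-O(\varepsilon)$ of forms.
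\end{proof}

We can now prove Theorem~\ref{main3}. Fix $\varepsilon>0$. The cubic surfaces that are neither smooth nor one-nodal form a locus of codimension at least two in $V$. By Ekedahl's sieve~\cite{Ekedahl}, the integral points that reduce into such a locus modulo some $p>M$ have upper density tending to zero as $M\to\infty$. Choose $M$ so that all but a proportion $\varepsilon$ of forms are mild at every $p>M$.

After discarding a further proportion $\varepsilon$, the forms of height at most $H$ map into a fixed compact set of nonsingular tuples in $V(\R)\times\prod_{p\leq M}V(\Z_p)$. Cover this set by finitely many products of the neighbourhoods in Lemma~\ref{uniform}. Apply Proposition~\ref{count} to each of them, and to each product of the corresponding sets $U_i$.

We find that, outside a set of upper density at most $2\varepsilon$, every element of $\prod_{v\in\Sigma}X_f(\Q_v)/\!\sim$ is represented by a rational point lying in $c_0$ at all $p>M$. By Theorem~\ref{main}, $C$ then contains every adelic point with smooth reduction at all $p>M$.

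Let $f$ be such a form, and let $P$ and $(\eta_v)$ be as in Theorem~\ref{main3}. Choose rational points $P_1,P_2$, both in $c_0$ at every $p>M$, with
\[
[P_2]=([P]\circ[P_1])\circ[\eta_v]\qquad\mbox{for all }v\in\Sigma .
\]
A rational point of class $([P]\circ[P_1])\circ[P_2]$ is universally equivalent to $\eta_v$ for $v\in\Sigma$. At every $p>M$ it is universally equivalent to $P$, and hence rationally equivalent to $\eta_p$. All these primes are mild, so Theorem~\ref{main2} gives $(\eta_v)\in C$. Since $\varepsilon$ was arbitrary, Theorem~\ref{main3} follows.

\begin{thebibliography}{99}

\bibitem{BLS} T.~Browning, P.~Le Boudec, and W.~Sawin, The Hasse principle for random Fano hypersurfaces, {\it Ann.\ of Math.} {\bf 197} (2023).

\bibitem{BZ} T.~Browning and A.~Zanoli, $99.99\%$ of cubic surfaces have a rational point, arXiv:2611.33932.

\bibitem{CTS} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, La descente sur les vari\'et\'es rationnelles, in {\it Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers 1979}, Sijthoff \& Noordhoff, 1980.

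\bibitem{Coray} D.~Coray, Algebraic points on cubic hypersurfaces, {\it Acta Arith.} {\bf 30} (1976).

\bibitem{Ekedahl} T.~Ekedahl, An infinite version of the Chinese remainder theorem, {\it Comment.\ Math.\ Univ.\ St.\ Paul.} {\bf 40} (1991).

\bibitem{Fulton} W.~Fulton, {\it Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{KSH} D.~Kanevsky, J.~Salazar, and M.~Harvey, $R$-equivalence on cubic surfaces I: existing cases with non-trivial universal equivalence, arXiv:2603.19215.

\bibitem{Kollar} J.~Koll\'ar, Unirationality of cubic hypersurfaces, {\it J.\ Inst.\ Math.\ Jussieu} {\bf 1} (2002).

\bibitem{LW} S.~Lang and A.~Weil, Number of points of varieties in finite fields, {\it Amer.\ J.\ Math.} {\bf 76} (1954).

\bibitem{Manin} Yu.~I.~Manin, {\it Cubic Forms: Algebra, Geometry, Arithmetic}, 2nd ed., North-Holland, 1986.

\bibitem{PV} B.~Poonen and J.~F.~Voloch, Random Diophantine equations, in {\it Arithmetic of Higher-Dimensional Algebraic Varieties}, Progr.\ Math.\ {\bf 226}, Birkh\"auser, 2004.

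\bibitem{Skinner} C.~Skinner, Forms over number fields and weak approximation, {\it Compositio Math.} {\bf 106} (1997).

\bibitem{SD62} H.~P.~F.~Swinnerton-Dyer, Two special cubic surfaces, {\it Mathematika} {\bf 9} (1962).

\bibitem{SD81} H.~P.~F.~Swinnerton-Dyer, Universal equivalence for cubic surfaces over finite and local fields, {\it Symposia Math.} {\bf 24} (1981).

\bibitem{SD01} H.~P.~F.~Swinnerton-Dyer, Weak approximation and $R$-equivalence on cubic surfaces, in {\it Rational Points on Algebraic Varieties}, Progr.\ Math.\ {\bf 199}, Birkh\"auser, 2001.

\bibitem{Tian} Z.~Tian, Weak approximation for cubic hypersurfaces, {\it Duke Math.\ J.} {\bf 164} (2015).

\end{thebibliography}

\end{document}
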